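# Free boundaries under gradient constraints: full and exact regularity in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the free boundary of a convex variational problem with a smooth, positively curved gradient constraint has no singular points, in any dimension, when the domain is $C^3$ and the lower-order term is nondegenerate. This includes elastic-plastic torsion. For $k\ge2$, the free boundary is $C^{k,\alpha}$ if and only if the corresponding part of the fixed boundary is $C^{k+1,\alpha}$. Regularity fails for $C^{2,1}$ domains. For the constraint $|Du|_q\le1$ with $q\ge2$ on smooth domains, singular points can occur exactly when $q\ge4$.

## 1. Introduction

### 1.1 The problem

We make the following assumptions throughout.

- $U\subset\mathbb R^n$, $n\ge2$, is a bounded open set with Lipschitz boundary.
- $K\subset\mathbb R^n$ is compact and strictly convex, with $C^1$ boundary and $0\in\operatorname{int}K$. Its gauge is $\gamma$, and its support function is $h(z)=\max_{\xi\in K}\xi\cdot z$.
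- $F,\varphi\in C^\infty(\mathbb R^n)$ and $g\in C^\infty(\mathbb R)$ satisfy $\Lambda^{-1}I\le D^2F\le\Lambda I$, $g''\ge0$ and $D\varphi\in\operatorname{int}K$.

In statements about analyticity, $F,g,\varphi$ are assumed analytic. Let $u$ minimize
$$J[v]=\int_U F(Dv)+g(v)\,dx\qquad\text{subject to }Dv\in K\text{ a.e.},\quad v=\varphi\text{ on }\partial U.$$
The **model problem** is $F=\frac12|\xi|^2$, $g=-\eta v$ with $\eta>0$, $\varphi=0$, and $K=\{|\xi|_q\le1\}$ with $1<q<\infty$. The case $q=2$ is elastic-plastic torsion.

By [TV] and [S2, Proposition 1], $u$ also minimizes $J$ subject to $\underline d\le v\le d$, where
$$d(x)=\min_{y\in\partial U}\{\varphi(y)+h(x-y)\},\qquad \underline d(x)=\max_{y\in\partial U}\{\varphi(y)-h(y-x)\}.$$
A point $y$ attaining the minimum is a *foot* of $x$, and the segment from $y$ to $x$ is a *ray*.

Since $\underline d<\varphi<d$ in $U$, the sets $P=\{u=d\}$ and $P^-=\{u=\underline d\}$ are disjoint and relatively closed in $U$. The *elastic set* $E=U\setminus(P\cup P^-)$ equals $\{\gamma(Du)<1\}$ by Lemma 5, and the free boundary is $\partial E\cap U$. Passing from $u$ to $-u$ exchanges the two obstacles, so it suffices to study
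$$\Gamma=\partial E\cap P.$$
In the model problem $u\ge0$, so $P^-=\emptyset$.

### 1.2 Previous results

For planar torsion, regularity of $\Gamma$ is due to Caffarelli–Rivière [CR] and Caffarelli–Friedman [CF]; see also [F].

Safdari [S1] treated the planar model problem for $1<q\le2$. Under conditions at the points where the normal is parallel to an axis, he proved that $\Gamma$ is $C^{k,\alpha}$ ($k\ge2$) or analytic where $\partial U$ is $C^{k+1,\alpha}$ or analytic. In [S2] he proved $C^{1,1}$ regularity of $u$ for general $J$ in all dimensions. He remarks there that his methods give free boundary regularity in two dimensions for analytic functionals, and leaves the general case open.

For $n\ge3$, the best result I know comes from the general theory of obstacle problems [C1, C2, KN, FGS]. Where the obstacle is nondegenerate, it gives smoothness outside a singular set of dimension at most $n-1$. For general smooth obstacles, singular points do occur [Sc].

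Lipschitz free boundaries have been obtained in related problems of singular stochastic control [SS, CQ]. There the solution is twice differentiable across the free boundary, whereas here $D^2u$ jumps.

### 1.3 New results

We use the following condition, which holds in the model problem:
$$g'\text{ and }g''\text{ have no common zero.}\tag{N}$$

**Theorem 1.** *Assume* (N). *Let $x_0\in\Gamma$ have foot $y_0$. Suppose that $\partial U$ is $C^3$ near $y_0$, and that $\partial K$ is $C^\infty$ with positive Gauss curvature near $Du(x_0)$.*

*(a) Near $x_0$, $\Gamma$ is a hypersurface of class $C^{1,\alpha}$ for every $\alpha<1$. It separates $E$ from the interior of $P$ and is transversal to the rays.*

*(b) For $k\ge2$ and $0<\alpha<1$,*
$$\Gamma\text{ is }C^{k,\alpha}\text{ near }x_0\iff\partial U\text{ is }C^{k+1,\alpha}\text{ near }y_0.$$
*If $\partial K$ is analytic near $Du(x_0)$, the same equivalence holds with "analytic" on both sides.*

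In particular, the torsion problem on a smooth domain in any dimension has a smooth free boundary, with no exceptional set.

Theorem 1 follows from a characterization of the singular points that needs no curvature assumption. Put
$$Q[v]=\operatorname{div}DF(Dv)-g'(v),\qquad f=Q[d]\quad\text{where }d\text{ is }C^2.$$
We say that a set *contains an asymptotic half-space at $x_0$* if there is a unit vector $e$ such that, for every $\varepsilon>0$, the set contains $\{(x-x_0)\cdot e>\varepsilon|x-x_0|\}\cap B_r(x_0)$ for some $r>0$.

**Theorem 2.** *Let $x_0\in\Gamma$, and let $d$ be $C^{k+1,\alpha}$ near $x_0$, with $k\ge1$ and $0<\alpha<1$. Then $f(x_0)\ge0$, and the following are equivalent.*

1. *$f(x_0)>0$.*
2. *Near $x_0$, $\Gamma$ is a $C^{k,\alpha}$ hypersurface (analytic if $d$ is) that separates $E$ from the interior of $P$ and is transversal to the rays.*
3. *Near $x_0$, $\Gamma$ is a $C^1$ hypersurface.*
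4. *$E$ contains an asymptotic half-space at $x_0$.*

*These conditions hold if* (N) *holds, $d$ is $C^3$ near $x_0$, and $h$ is $C^2$ near $x_0-y_0$, where $y_0$ is the foot of $x_0$.*

In [S1], $h$ is a $p$-norm with $p\ge2$, and $d$ is shown to be $C^{k+1,\alpha}$ at the points considered. Thus Theorem 2 contains the main theorem of [S1].

**Corollary 3.** *Let $\partial U$ and $\partial K$ be $C^\infty$, with no curvature assumption, and let $g(v)=g_0(v)-\eta v$. For almost every $\eta\in\mathbb R$, the free boundary is a $C^\infty$ hypersurface.*

The next theorem shows that the hypotheses on $\partial U$ and $\partial K$ in Theorem 1 are needed.

**Theorem 4.** *Consider the model problem.*

*(a) If $2\le q<4$ and $\partial U$ is $C^4$, then in every dimension $\Gamma$ is a $C^{1,\alpha}$ hypersurface for some $\alpha>0$. The same holds for $1<q<2$ if, in addition, $\partial U$ has positive principal curvatures.*

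*(b) For every $q\ge4$ there is an analytic, uniformly convex planar domain for which $\Gamma$ is not a $C^1$ curve.*

*(c) For $q=2$ there is a uniformly convex planar domain of class $C^{2,1}$ for which $\Gamma$ is not a $C^1$ curve.*

All statements are interior to $U$. We make no claim about the points where $\overline\Gamma$ meets $\partial U$.

The main new step is Proposition 7. The constraint supplies a positive supersolution $1-\mu\cdot Du$ in $E$, and we show that it controls the whole gradient of $d-u$.

## 2. Preliminaries

The functions $\gamma$ and $h$ are $C^1$ away from $0$. If $\xi\in K$ and $h(\mu)=1$, then $\xi\cdot\mu\le1$, and
$$\xi\cdot\mu=1\iff\xi=Dh(\mu)\iff\xi\in\partial K\text{ and }\mu=D\gamma(\xi).\tag{2.1}$$
Also $d(x)\le d(z)+h(x-z)$ for all $x,z$, and $d=\varphi$ on $\partial U$.

By the obstacle formulation, $Q[u]\ge0$ weakly in $U\setminus P^-$, and $Q[u]=0$ in $E$. Hence $u\in C^\infty(E)$. With $a=D^2F(Du)$ and $L=\operatorname{div}(aD\,\cdot)$,
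$$Lu_i=g''(u)u_i\quad\text{in }E.\tag{2.2}$$
For $v\in C^2$, let $\bar a_v=\int_0^1D^2F(Du+tD(v-u))\,dt$. In $U\setminus P^-$,
$$\operatorname{div}\big(\bar a_vD(v-u)\big)=\operatorname{div}DF(Dv)-\operatorname{div}DF(Du)\le\operatorname{div}DF(Dv)-g'(u).\tag{2.3}$$

The next two lemmas are local versions of results in [S1, S2]. We prove them because our hypotheses are weaker.

**Lemma 5.**

*(a) Each $x\in P$ has exactly one foot $y$. The segment $(y,x]$ lies in $P$, and $u$ is differentiable at $x$ with $Du(x)=Dh(x-y)$.*

*(b) If $v\in C^2$ touches $u$ from above at $x\in P$, then $Q[v](x)\ge0$. In particular $f\ge0$ on $P$ wherever $f$ is defined.*

*(c) If $h(\mu)=1$, then $1-\mu\cdot Du>0$ in $E$.*

*Proof.* (a) Let $y$ be a foot. No $y'\in\partial U$ lies on $(y,x]$, since $\varphi(y')-\varphi(y)<h(y'-y)$ would contradict minimality. For $z\in(y,x]$,
$$u(z)\ge u(x)-h(x-z)=\varphi(y)+h(z-y)\ge d(z),$$
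so $z\in P$.

Let $l$ be the affine function with $l(x)=u(x)$ and gradient $Dh(x-y)$. Since $u\le\varphi(y)+h(\cdot-y)$, there are $\varepsilon_r\to0$ such that $l+\varepsilon_rr-u\ge0$ in $B_{4r}(x)$. By (2.3) and the weak Harnack inequality [GT, Theorem 8.18], the mean of this function over $B_{2r}(x)$ is $o(r)$. It is uniformly Lipschitz, so it is $o(r)$ uniformly on $B_r(x)$. Thus $Du(x)=Dh(x-y)$. By (2.1) this determines the direction of $x-y$, and hence $y$.

(b) Otherwise, by (2.3), $v-u$ is a nonnegative strict supersolution near $x$ that vanishes at $x$. This contradicts the strong maximum principle.

(c) The function $\phi=1-\mu\cdot Du\ge0$ satisfies $L\phi-g''(u)\phi=-g''(u)\le0$ in $E$. If $\phi(x)=0$, then $\phi$ vanishes on the component of $E$ containing $x$. Let $z$ be the first point outside $E$ on the half-line $x-t\mu$, $t>0$. Then $u$ has slope $1$ in the direction $\mu$ on $[z,x]$.

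If $z\in P\cup\partial U$, then $u(x)=d(z)+h(x-z)\ge d(x)$, a contradiction. If $z\in P^-$, apply (a) to $-u$. It shows that $u$ is differentiable at $z$, and that a segment starting at $z$ in the direction $D\gamma(Du(z))$ lies in $P^-$. This direction is $\mu$ by (2.1), contradicting $(z,x]\subset E$. ∎

Let $\nu$ be the inner unit normal of $\partial U$. Where $\partial U$ is $C^1$, define
$$\xi(y)=D\varphi(y)+\lambda(y)\nu(y),\qquad \mu(y)=D\gamma(\xi(y)),\qquad X(y,s)=y+s\mu(y),$$
where $\lambda(y)$ is the unique positive number with $\xi(y)\in\partial K$.

**Lemma 6.** *Let $x_0\in P$ have foot $y_0$, and put $s_0=h(x_0-y_0)$. Suppose that $\partial U$ near $y_0$ and $\partial K$ near $Du(x_0)$ are $C^{m,\alpha}$ ($m\ge2$, $0\le\alpha\le1$), or analytic. Then $d$ has the same regularity near $x_0$. The map $X$ is a $C^{m-1,\alpha}$ diffeomorphism near $(y_0,s_0)$, and at $x=X(y,s)$,*
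$$d=\varphi(y)+s,\qquad Dd=\xi(y),\qquad D^2d=A:=A_0(I+sGA_0)^{-1}.\tag{2.4}$$
*Here $G=D^2\gamma(\xi(y))$, and $A_0=A_0(y)$ is the symmetric matrix with $A_0\mu=0$ and $A_0\tau=\partial_\tau\xi$ for tangent vectors $\tau$. At $y_0$, the matrix $I+sGA_0$ is invertible for $0\le s\le s_0$.*

*Proof.* Suppose that a point $y$ near $y_0$ is a foot of $x\in U$, and put $\mu'=(x-y)/h(x-y)$. Minimality gives $Dh(\mu')-D\varphi(y)=\lambda\nu$ for some real $\lambda$. Then $\lambda\,\mu'\cdot\nu=1-\mu'\cdot D\varphi>0$. Also $\mu'\cdot\nu\ge0$, because the ray enters $U$. Therefore $\lambda>0$, and
$$Dh(x-y)=\xi(y),\qquad x=X(y,h(x-y)),\qquad\mu(y)\cdot\nu(y)>0.\tag{2.5}$$
In particular $\xi(y_0)=Du(x_0)$. By the implicit function theorem, $\xi$, $\mu$ and $X$ are $C^{m-1,\alpha}$ for $y$ near $y_0$.

Since $\xi\cdot\mu=1$ and $G\xi=0$, the differential of $\varphi(y)+s$ is $\xi\cdot DX$. So wherever $DX$ is invertible, the locally defined function $\tilde d=(\varphi(y)+s)\circ X^{-1}$ has gradient $\xi\circ X^{-1}$ and is $C^{m,\alpha}$. This applies at $s=0$, where its Hessian is $A_0$.

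In general $DX(y,s)=(I+sGA_0)DX(y,0)$. Hence, where this is invertible, $D^2\tilde d=A$ and
$$\partial_sA=-AGA\le0,\qquad(I+sGA_0)^{-1}=I-sGA.\tag{2.6}$$

Fix $y=y_0$, and suppose that $s_*\le s_0$ is the first positive zero of $\det(I+sGA_0)$. For $0<s<s_*$, the function $\tilde d\ge d\ge u$ touches $u$ at $X(y_0,s)\in P$. By Lemma 5(b), $\operatorname{tr}(D^2F(\xi)A)$ is bounded below. Since $A\le A_0$, the matrix $A$ stays bounded as $s\uparrow s_*$. By (2.6), so does $(I+sGA_0)^{-1}$, a contradiction.

Finally, feet of points near $x_0$ are near the unique foot $y_0$. So (2.5) gives $d=\tilde d$ near $x_0$. ∎

Besides standard elliptic theory, we use two results on obstacle problems.

**(O1)** [BK, G] If the obstacle $d$ is $C^{2,\alpha}$ near $x_0\in P$, then $u$ is $C^{1,1}$ near $x_0$.

**(O2)** [FGS, Theorem 1.1 and Section 4], extending [C1, C2]. Let $w\ge0$ solve $\operatorname{div}(\bar aDw)=\tilde f\chi_{\{w>0\}}$ near $0\in\partial\{w>0\}$. Assume that $\bar a$ is symmetric, Lipschitz and uniformly elliptic, and that $\tilde f$ is positive and Hölder continuous. Then along a sequence $r\to0$, the functions $r^{-2}w(r\,\cdot)$ converge in $C^1_{\rm loc}$ either to a nonzero quadratic form or to $c(x\cdot e)_+^2$, with $c>0$ and $|e|=1$. In the second case, $\partial\{w>0\}$ is a $C^{1,\beta}$ hypersurface near $0$ for some $\beta>0$.

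## 3. Proof of Theorem 2

Let $\mu=(x_0-y_0)/h(x_0-y_0)$, and translate so that $x_0=0$. Set
$$w=d-u,\qquad\phi=1-\mu\cdot Du.$$
We work in a small ball that misses $P^-$. By (O1), $a$ and $\bar a=\bar a_d$ are Lipschitz there. We have $Dw=0$ on $P$ and $D^2w=0$ a.e. on $P$. Hence
$$\operatorname{div}(\bar aDw)=\tilde f\chi_{\{w>0\}},\qquad\tilde f=f+g'(d)-g'(u)\in C^{0,\alpha},\tag{3.1}$$
and $\tilde f(0)=f(0)\ge0$ by Lemma 5(b).

Since $\mu\cdot Du(0)=1$, equation (2.2) and Lemma 5(c) give
$$\phi>0\quad\text{and}\quad L\phi\le0\qquad\text{in }E\text{ near }0.\tag{3.2}$$
The $C^{1,\alpha}$ function $1-\mu\cdot Dd$ is nonnegative and vanishes at $0$, so its gradient vanishes there too. Therefore
$$0\le\phi=\partial_\mu w+O(|x|^{1+\alpha}).\tag{3.3}$$

### 3.1 The key estimate

**Proposition 7.** *If $f(0)>0$, then near $0$*
$$|Dw|\le C\,\partial_\mu w+C'|x|^{1+\alpha}.\tag{3.4}$$

The proof uses the device of adding $|x-z|^2$ to an auxiliary function, as in the monotonicity arguments of Alt [A] and Caffarelli [C2]. We apply it at every dyadic scale, with summable losses. It requires neither flatness of $\Gamma$ nor differentiability of $f$.

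*Proof.* Let $V(x)=Dd(0)+D^2d(0)x-Du(x)$. For some $C_0$, near $0$,
$$|V|\le C_0|x|,\qquad|V-Dw|\le C_0|x|^{1+\alpha},\qquad|LV|\le C_0\ \text{ in }E.\tag{3.5}$$
The last bound follows from (2.2) and the Lipschitz continuity of $a$. The second bound gives $|V|\le C_0|x|^{1+\alpha}$ on $P$.

As $x\to0$ in $E$,
$$\operatorname{tr}(aDV)=\operatorname{tr}(aD^2d(0))-g'(u)\to f(0)>0.$$
So $|DV|$ is bounded below in $E$ near $0$. Moreover, $L|V|^2\ge2\Lambda^{-1}|DV|^2-2C_0|V|$, and $L|x-z|^2$ is bounded. Hence there are $c_1>0$ and $r_0\le1$ such that
$$L\big(|V|^2-c_1|x-z|^2\big)\ge c_1\quad\text{in }E\cap B_{r_0},\quad\text{for all }z\in B_{r_0}.\tag{3.6}$$

Put $r_j=2^{-j}r_0$ and $\theta_j=64C_0r_j^\alpha/c_1$. Decrease $r_0$ so that $C_0\theta_0\le1$ and so that (3.2) and (3.5) hold in $\overline B_{r_0}$. We claim that
$$|V|\le M_j\phi+8C_0r_j^{1+\alpha}\quad\text{in }\overline B_{r_j},\qquad\text{where }M_{j+1}=(1+C_0\theta_j)M_j.\tag{3.7}$$

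The set $\{x\in\overline B_{r_0}:|V|\ge8C_0r_0^{1+\alpha}\}$ is a compact subset of $E$, where $\phi>0$. So (3.7) holds for $j=0$ if $M_0$ is large.

Assume (3.7) for $j$. Write $r=r_j$ and $\theta=\theta_j$, and let $z\in\overline B_{r/2}$. If $z\in P$, the required bound follows from (3.5). If $z\in E$, choose a unit vector $e$ with $e\cdot V(z)=|V(z)|$. On $E\cap B_{r/2}(z)\subset B_r$, consider
$$\Psi=e\cdot V+\frac\theta r\big(|V|^2-c_1|x-z|^2\big)-M_{j+1}\phi.$$
By (3.2), (3.5) and (3.6), $L\Psi\ge-C_0+c_1\theta/r\ge0$. Since $|V|\le C_0r$,
$$\Psi\le(1+C_0\theta)\big(|V|-M_j\phi\big)-\frac{c_1\theta}{r}|x-z|^2.$$
On $\partial B_{r/2}(z)$, the induction hypothesis gives
$$\Psi\le16C_0r^{1+\alpha}-c_1\theta r/4=0.$$
On $P\cap\overline B_r$ we have $\Psi\le2|V|\le2C_0r^{1+\alpha}$. By the maximum principle,
$$|V(z)|-M_{j+1}\phi(z)\le\Psi(z)\le2C_0r^{1+\alpha}\le8C_0r_{j+1}^{1+\alpha}.$$
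This proves (3.7).

Since $\sum\theta_j<\infty$, the $M_j$ are bounded. Applying (3.7) for $r_{j+1}<|x|\le r_j$ gives $|V|\le C\phi+32C_0|x|^{1+\alpha}$. Now (3.3) and (3.5) give (3.4). ∎

### 3.2 Condition 1 implies condition 2

**The point is regular.** Apply (O2) to (3.1). By (3.4), the blow-up $w_0$ satisfies $|Dw_0|\le C\partial_\mu w_0$ in $\mathbb R^n$. If $w_0$ were a quadratic form, $\partial_\mu w_0$ would be linear and nonnegative, hence zero. This would force $w_0=0$.

So $w_0$ is a half-space solution, and $\Gamma$ is a $C^{1,\beta}$ hypersurface near $0$, where we may take $\beta\le\alpha$. Each side of $\Gamma$ lies entirely in $E$ or entirely in $P$, and at least one lies in $E$. If both did, (3.1) would make $\operatorname{tr}(a(0)D^2w_0)$ constant, which is false.

**Transversality.** Each $u_i$ solves (2.2) and equals $d_i\in C^{1,\alpha}$ on $\Gamma$. By [GT, Corollary 8.36],
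$$u,w\in C^{2,\beta}(\overline E)\quad\text{near }0.\tag{3.8}$$
Rotate so that $e_n$ is the normal at $0$ pointing into $E$. Since $Dw=0$ on $\Gamma$ and $f(0)>0$, the limit of $D^2w$ at $0$ from $E$ is $c\,e_n\otimes e_n$ with $c>0$. Evaluating (3.4) at $te_n$ and letting $t\downarrow0$ gives $\mu\cdot e_n>0$.

**Higher regularity.** We use the transform of Kinderlehrer and Nirenberg [KN]:
$$\zeta=(x',w_n(x)),\qquad\psi(\zeta)=x_n\zeta_n-w(x).$$
Near $0$, it maps $\overline E$ diffeomorphically onto $\{\zeta_n\ge0\}$, and $D\psi=(-D'w,x_n)$. Thus $\psi\in C^{2,\beta}$, $\psi=0$ on $\{\zeta_n=0\}$, and $\Gamma$ is the graph $x_n=\psi_n(x',0)$. For $i,j<n$,
$$w_{nn}=\frac1{\psi_{nn}},\qquad w_{in}=-\frac{\psi_{in}}{\psi_{nn}},\qquad w_{ij}=-\psi_{ij}+\frac{\psi_{in}\psi_{jn}}{\psi_{nn}}.$$

The equation $Q[d-w]=0$ becomes $\mathcal G(\zeta,\psi,D\psi,D^2\psi)=0$. The function $\mathcal G$ is smooth in its last argument, and it and these derivatives are $C^{k-1,\alpha}$ in the other arguments. Its derivative $(\mathcal G_{ij})$ in the last argument at $\zeta=0$ is $Ta(0)T$, where $T=\operatorname{diag}(1,\dots,1,c)$. So the equation is elliptic near $0$.

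Taylor expansion gives, uniformly in $\zeta_0$ near $0$,
$$\big|\mathcal G_{ij}|_{\zeta_0}\,\big(\psi_{ij}(\zeta)-\psi_{ij}(\zeta_0)\big)\big|\le C|\zeta-\zeta_0|^{\min(\alpha,2\beta)}.$$
The pointwise Schauder estimates for constant coefficients, in the interior and at a flat boundary, yield $\psi\in C^{2,\min(\alpha,2\beta)}$. After finitely many repetitions, $\psi\in C^{2,\alpha}$.

For $k\ge2$, tangential difference quotients and Schauder estimates give $\psi\in C^{k+1,\alpha}$. For analytic data, $\psi$ is analytic [M, §§6.7–6.8]. Hence $\Gamma$ is $C^{k,\alpha}$, respectively analytic.

### 3.3 The remaining implications

Clearly 2 implies 3. If 3 holds, one side of $\Gamma$ lies in $E$, which gives 4.

Suppose that 4 holds and $f(0)=0$. The right side of (3.1) is then $O(|x|^\alpha)$. Since $w\ge0=w(0)$, Harnack's inequality gives $w=O(|x|^{2+\alpha})$. Interior gradient estimates give $Dw=O(|x|^{1+\alpha})$. By (3.3),
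$$\phi=O(|x|^{1+\alpha}).\tag{3.9}$$

After a linear change of variables, we may assume that $a(0)=I$ and that the direction in condition 4 is $e_n$. Put $b=\alpha/2$, $t=x_n/|x|$, and
$$v=|x|^{1+b}(t+\delta t^2-\varepsilon).$$
Then
$$\Delta v=|x|^{b-1}\Big[b(n+b)t+2\delta-\delta(1-b)(n+1+b)t^2-\varepsilon(1+b)(n-1+b)\Big].$$
Choose $\delta>0$ and then $\varepsilon>0$ small, so that $\Delta v\ge\delta|x|^{b-1}$ for $t\ge0$.

Since $a$ is Lipschitz, $Lv=\Delta v+O(|x|^b)$. So for small $r$ we have $Lv\ge0$ in $\mathcal C=\{t>\varepsilon/2\}\cap B_r$, and $\overline{\mathcal C}\setminus\{0\}\subset E$. On the lateral boundary of $\mathcal C$ we have $v\le0$. On its spherical part, $\phi$ has a positive minimum. By (3.2), $\phi\ge cv$ in $\mathcal C$ for some $c>0$. On the $x_n$-axis this contradicts (3.9). Hence 4 implies 1.

By Lemma 5(b), $\{f<0\}\subset E$ near $x_0$. We have therefore also proved:

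$(*)$ *If $f(x_0)=0$, then $\{f<0\}$ contains no asymptotic half-space at $x_0$. In particular, any differentiable function touching $f$ from above at $x_0$ has zero gradient there.*

### 3.4 Nondegeneracy

Assume (N), that $d$ is $C^3$ near $0$, and that $h$ is $C^2$ near $\mu$. Suppose $f(0)=0$. Then $Df(0)=0$ by $(*)$.

For small $t\ge0$ let $H_t=D^2d(-t\mu)$, and fix $M>\|D^2h(\mu)\|$. For $t>0$, the function
$$(z,z')\mapsto d(-t\mu+z')+h(t\mu+z-z')-d(z)$$
is nonnegative and vanishes at $(0,0)$. Its Hessian there is nonnegative, so
$$H_0z\cdot z\le H_tz'\cdot z'+\frac Mt|z-z'|^2.$$
Taking $z'=z-\frac tMH_0z$ gives $H_t\ge H_0+\frac tMH_0^2-o(t)I$.

Along the ray, $Dd$ is constant and $d(-t\mu)=u(0)-t$. Therefore
$$f(-t\mu)\ge t\Big[\frac1M\operatorname{tr}\big(a(0)H_0^2\big)+g''(u(0))\Big]-o(t).$$
Since $Df(0)=0$, we get $H_0=0$ and $g''(u(0))=0$. Then $f(0)=0$ gives $g'(u(0))=0$, contradicting (N). This completes the proof of Theorem 2. ∎

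## 4. Proofs of Theorem 1 and Corollary 3

**Proof of Theorem 1.** Positive curvature of $\partial K$ implies that $h$ is smooth near $x_0-y_0$. By Lemma 6, $d$ is as regular near $x_0$ as $\partial U$ is near $y_0$. Theorem 2 now gives (a) and the implication "$\Leftarrow$" in (b).

Conversely, let $\Gamma$ be $C^{k,\alpha}$ near $x_0$, with $k\ge2$. We first show that $u$ has one more derivative than $\Gamma$. Such a gain is a known feature of oblique boundary conditions [L], and here it has a short proof. All statements below are local near $x_0$.

As in (3.8), $u\in C^{2,\alpha}(\overline E)$. Suppose $u\in C^{m,\alpha}(\overline E)$ with $2\le m\le k$, and let $\Phi=\gamma(Du)$. In $E$,
$$a_{ij}\partial_{ij}u_l=R_l:=g''(u)u_l-F_{ijp}(Du)\,u_{ij}u_{pl},$$
$$a_{ij}\partial_{ij}\Phi=\gamma_l(Du)R_l+a_{ij}\gamma_{lp}(Du)\,u_{li}u_{pj}.$$
Both right sides belong to $C^{m-2,\alpha}(\overline E)$. Since $\Phi=1$ on $\Gamma$, Schauder theory gives $\Phi\in C^{m,\alpha}(\overline E)$.

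The chain rule gives
$$D\gamma(Du)\cdot Du_l=\partial_l\Phi\quad\text{on }\Gamma.$$
By (a), this is an oblique boundary condition for $u_l$. Its coefficients and data are $C^{m-1,\alpha}$. Schauder theory for the oblique problem [GT, §6.7] gives $u_l\in C^{m,\alpha}(\overline E)$ for every $l$. By induction, $u\in C^{k+1,\alpha}(\overline E)$.

We now recover $\partial U$ from $\Gamma$. The foot of $x\in\Gamma$ is $Y(x)=x-s\mu$, where $\mu=D\gamma(Du(x))$ and $s$ solves
$$s+\varphi(x-s\mu)=u(x).$$
The $s$-derivative of the left side is $1-\mu\cdot D\varphi>0$, so $Y$ is $C^{k,\alpha}$ on $\Gamma$.

The map $Y$ is also the restriction to $\Gamma$ of the $y$-component of $X^{-1}$, whose differential has kernel $\mathbb R\mu$. By transversality, $Y$ is a regular $C^{k,\alpha}$ parametrization of $\partial U$ near $y_0$. By (2.5), the nonzero $C^{k,\alpha}$ field $Du(x)-D\varphi(Y(x))$ is normal to $\partial U$ at $Y(x)$. A $C^{k,\alpha}$ hypersurface with a $C^{k,\alpha}$ normal is $C^{k+1,\alpha}$.

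In the analytic case, the argument above shows that $u\in C^\infty(\overline E)$. It solves an analytic elliptic equation with the analytic oblique condition $\gamma(Du)=1$ on an analytic boundary. So it is analytic up to $\Gamma$ [M, §§6.7–6.8], and $Y$ is an analytic parametrization. ∎

**Proof of Corollary 3.** The open set $\Omega\subset U$ where $d$ is $C^\infty$ does not depend on $\eta$, and it contains $P$ by Lemma 6. On $\Omega$ we have $f=f_0+\eta$, with $f_0$ independent of $\eta$. If $\Gamma$ is not smooth near $x_0$, Theorem 2 and $(*)$ give $f_0(x_0)=-\eta$ and $Df_0(x_0)=0$. By Sard's theorem, such $\eta$ form a null set. The same argument applies to $P^-$. ∎

## 5. Proof of Theorem 4

In this section $f=\eta+\Delta d$.

### 5.1 Regularity for $q<4$

The case $q=2$ follows from Theorem 1.

**The case $1<q<2$.** Here $h=|\cdot|_p$ with $p>2$. Let $y_0$ be the foot of $x_0\in\Gamma$. If $\nu_i(y_0)=0$, then $e_i$ is tangent to $\partial U$, $(x_0-y_0)_i=0$, and $h_{ii}(x_0-y_0)=0$. Since $\partial U$ has positive curvature, $y\mapsto h(x_0-y)$ has negative second derivative along a curve in $\partial U$ with velocity $e_i$. This contradicts minimality.

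So no coordinate of $Du(x_0)$ vanishes. At such points $\partial K$ is smooth with positive curvature, and Theorem 1 applies.

**The case $2<q<4$.** Put $\sigma=\min(1,q-2)$, so that $\gamma$ is $C^{2,\sigma}$ away from $0$. By Lemma 6, $d$ is $C^{2,\sigma}$ near any $x_0\in\Gamma$. By Theorem 2 it suffices to exclude $f(x_0)=0$, so assume this equality.

Use the coordinates $(y,s)$ of Lemma 6. Since $\partial U$ is $C^4$, the map $\xi=\nu/\gamma(\nu)$ is $C^{2,\sigma}$. Hence $\mu$, $A_0$ and $X$ are $C^{1,\sigma}$. Let $Z=\{i:\xi_i(y_0)=0\}$, and split
$$G=(q-1)\big[\operatorname{diag}(|\xi_i|^{q-2})-\mu\otimes\mu\big]=G_1+G_2,\qquad G_2=(q-1)\sum_{i\in Z}|\xi_i|^{q-2}e_i\otimes e_i.$$
Then $G_1$ is $C^{1,\sigma}$ near $y_0$, and $G_2(y_0)=0$.

For $0\le t\le1$, the symmetric matrices $\Theta_t=A_0\big(I+s(G_1+tG_2)A_0\big)^{-1}$ are defined near $x_0$ and satisfy $\partial_t\Theta_t=-s\Theta_tG_2\Theta_t$. Thus, with $\hat f=\eta+\operatorname{tr}\Theta_0\in C^{1,\sigma}$,
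$$f=\hat f-(q-1)s\sum_{i\in Z}|\partial_id|^{q-2}\int_0^1|\Theta_te_i|^2\,dt.\tag{5.1}$$
So $\hat f\ge f$, with equality on the line $y=y_0$. By $(*)$, $D\hat f(x_0)=0$, and hence $\hat f=O(|x-x_0|^{1+\sigma})$.

Let $A=D^2d(x_0)$. By (2.6), $0=\partial_sf=-\operatorname{tr}(AGA)$ at $x_0$, so $GA=0$. Since $A\mu=0$, it follows that $Ae_i=0$ for all $i\notin Z$. But $\operatorname{tr}A=-\eta\ne0$, so $Ae_i\ne0$ for some $i\in Z$.

For this $i$ we have $\partial_id(x)=Ae_i\cdot(x-x_0)+o(|x-x_0|)$, and $\Theta_t=A$ at $x_0$. On each cone $\{Ae_i\cdot(x-x_0)>\varepsilon|x-x_0|\}$, formula (5.1) therefore gives, near $x_0$,
$$f\le C|x-x_0|^{1+\sigma}-c_\varepsilon|x-x_0|^{q-2}.$$
Because $q<4$, we have $q-2<1+\sigma$. So $\{f<0\}$ contains an asymptotic half-space, contradicting $(*)$. This proves (a).

### 5.2 The two counterexamples

Take $n=2$ and $\eta=1$. Let $j=1$ if $q=2$, and $j=2$ if $q\ge4$. For a large constant $M$, let $U$ be bounded by the curve
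$$\theta\mapsto\int_0^\theta\rho(\tau)(\cos\tau,\sin\tau)\,d\tau,\qquad\rho(\theta)=3-j+M|\sin\theta|^j.$$
The curve closes because $\rho$ is $\pi$-periodic, and $\rho$ is its radius of curvature. So $U$ is uniformly convex. It is $C^{2,1}$ for $j=1$ and analytic for $j=2$. It is symmetric about the $x_2$-axis, lies in $\{x_2>0\}$, and contains $\{0\}\times(0,2)$.

We will find $x_0\in\Gamma$ with $f(x_0)=0$. By Theorem 2, this proves (b) and (c).

**Step 1: a lower bound for $d$.** Let $x\in U$ with $x_2\le31$, and let $y$ be a foot of $x$. Write
$$\xi=\xi(y)=|\xi|(-\sin\theta,\cos\theta)\ \text{ with }|\theta|\le\pi,\qquad t=|\xi-e_2|,\qquad\ell=(x_2-1)_+.$$
By (2.5), $d(x)=(x-y)\cdot\xi$. With constants $c,C>0$ independent of $M$, we have $t\le C|\theta|$ and
$$-y\cdot\xi=|\xi|\int_0^\theta\rho(\tau)\sin(\theta-\tau)\,d\tau\ge(3-j)(|\xi|-\xi_2)+cMt^{j+2}.$$

If $q=2$, then $|\xi|=1$ and $1-\xi_2=t^2/2$. If $q\ge4$, then $1-\xi_2=O(t^4)$ and $|\xi|-\xi_2=t^2/2+O(t^4)$. Using $|\xi_1|\le t$, we obtain in both cases
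$$d(x)\ge x_2-\tfrac12x_1^2+\tfrac12(|x_1|-t)^2-\tfrac12\ell^jt^2+(cM-C)t^{j+2}.\tag{5.2}$$

**Step 2: a barrier.** Put
$$v=x_2-\tfrac12x_1^2+S,\qquad S=\kappa\,\ell^j(3jx_1^2-\ell^2),\qquad\kappa=30^{-j}/24.$$
As distributions, $\Delta S=3j\kappa x_1^2\,\partial_2^2(\ell^j)\ge0$. Hence $\Delta v\ge-1$.

For $\ell\le30$, the inequality $x_1^2\le2(|x_1|-t)^2+2t^2$ gives
$$S\le\tfrac12(|x_1|-t)^2+\tfrac12\ell^jt^2-\kappa\ell^{j+2}.$$
For large $M$, Young's inequality gives $\ell^jt^2\le\kappa\ell^{j+2}+(cM-C)t^{j+2}$. Together with (5.2), this shows that $v\le d$ in $U'=U\cap\{x_2<31\}$.

On $\{x_2=31\}$ we have $v\le31-900/24<0$. So $v\le0\le u$ on $\partial U'$. On the open set $\{v>u\}\cap U'$ we have $u<d$, so $\Delta u=-1$ and $v-u$ is subharmonic there. By the maximum principle this set is empty. In particular,
$$s=v(0,s)\le u(0,s)\le d(0,s)\le s\qquad\text{for }0<s\le1.$$

**Step 3: the singular point.** Let $s_0\ge1$ be the largest $s$ with $(0,s)\in\overline U$ and $u(0,s)=s$. Then $x_0=(0,s_0)$ lies in $P$ and has foot $0$. By Lemma 6, $d(0,s)=s$ for $s$ near $s_0$. So the points just above $x_0$ lie in $E$, and $x_0\in\Gamma$.

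At the foot $0$ we have $A_0=-(3-j)^{-1}e_1\otimes e_1$.

- If $q\ge4$, then $G=D^2\gamma(e_2)=0$. By (2.4), $f(x_0)=1-1=0$.
- If $q=2$, then $G=e_1\otimes e_1$. Lemma 6 gives $s_0<2$ and $f(x_0)=1-(2-s_0)^{-1}$. Since $s_0\ge1$ and $f(x_0)\ge0$, again $f(x_0)=0$.

This completes the proof of Theorem 4. ∎
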